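# Fpqc descent for algebraic spaces and algebraic stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fpqc descent is effective for quasi-separated algebraic spaces, and more generally for algebraic stacks with quasi-affine diagonal. No finiteness hypothesis is needed. It follows that every algebraic stack with quasi-separated diagonal is an fpqc stack. We also show that the hypotheses cannot be dropped. There is an algebraic stack that is not an fpqc stack, and fpqc descent is not effective for general algebraic spaces. The Artin $n$-stack $K(\mathbb G_m,n)$ is an fpqc sheaf exactly when $n\le 2$.

## 1. Introduction

Artin [Ar] proved that the étale and fppf topologies give the same algebraic spaces and stacks. Toën [To] extended this to higher and derived stacks: Artin $n$-stacks are fppf sheaves, and a flat, locally finitely presented atlas can be replaced by a smooth one. Grothendieck's descent theory, however, applies to all fpqc covers. This leaves two basic questions.

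1. Is fpqc descent effective for algebraic spaces and algebraic stacks?
2. Is every algebraic stack, or every Artin $n$-stack, an fpqc sheaf?

They do not reduce formally to the fppf case, because a flat algebra need not be a filtered colimit of flat finitely presented algebras [SP, 0ATE].

**Previous results.** Effective fpqc descent was known for quasi-affine and for polarized schemes (Grothendieck), for ind-quasi-affine schemes (Gabber, [SP, 0APK]), and for quasi-compact étale algebraic spaces (Rydh [Ry1]). Gabber proved that algebraic spaces are fpqc sheaves [SP, 0APL]. Algebraic stacks were known to be fpqc stacks when the diagonal is quasi-affine [LMB, 10.7] or ind-quasi-affine [SP, 0GRH]. This does not cover the classifying stack of an elliptic curve.

In higher degrees, étale cohomology with torsion coefficients satisfies fpqc descent; see [BM] and [CSST]. Stefanich [St] showed that invertible linear categories over a G-ring come from étale $\mathbb G_m$-gerbes. For such rings, this is closely related to the case $G=\mathbb G_m$ of Corollary C(2) below. To my knowledge both questions were open, even for smooth proper algebraic spaces in the first case and stacks of finite presentation in the second.

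**Theorem A.** *Let $\{Y_i\to Y\}$ be an fpqc covering of schemes and $F$ an fpqc stack over $Y$. Suppose that each $F\times_Y Y_i$ is an algebraic stack with quasi-affine diagonal over $Y_i$. Then $F$ is an algebraic stack with quasi-affine diagonal over $Y$.*

*Thus fpqc descent is effective for algebraic stacks with quasi-affine diagonal, and for quasi-separated algebraic spaces.*

In particular, every fpqc descent datum of quasi-separated schemes is effective in algebraic spaces.

**Theorem B.** *Every algebraic stack with quasi-separated diagonal is an fpqc stack. More generally, an Artin $n$-stack is an fpqc sheaf if its Isom stacks over affine schemes are algebraic $1$-stacks with quasi-affine diagonal. So is any derived Artin stack whose truncation has this property.*

**Corollary C.** *Let $G$ be a flat group algebraic space, locally of finite presentation over a scheme $Y$.*

1. *If $G\to Y$ is quasi-separated, every fpqc $G$-torsor is an algebraic space, and $H^1_{\rm fppf}(Y,G)=H^1_{\rm fpqc}(Y,G)$.*
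2. *If $G\to Y$ is quasi-affine and commutative, then $H^2_{\rm fppf}(Y,G)=H^2_{\rm fpqc}(Y,G)$.*

*For smooth $G$ one may replace "fppf" by "étale". In particular, $H^2_{\rm et}(Y,\mathbb G_m)=H^2_{\rm fpqc}(Y,\mathbb G_m)$ for every scheme $Y$.*

Both comparisons fail one degree higher.

**Theorem D.** *Let $k$ be an uncountable algebraically closed field. There are strictly henselian local $k$-algebras $R_1,R_2$ such that*
$$H^2_{\rm fpqc}(R_1,\mathbb Z)\ne0,\qquad H^2_{\rm fpqc}(R_1,G)\neq 0,\qquad H^3_{\rm fpqc}(R_2,\mathbb G_m)\ne0,$$
*where $G$ is any non-affine smooth connected commutative $k$-group.*

**Corollary E.**

1. *Let $k$ be as above, let $q\in k^\times$ have infinite order, and put $G=\mathbb G_m/q^{\mathbb Z}$. The algebraic stack $BG$ is not an fpqc stack. Some fpqc $G$-torsor is not an algebraic space, so fpqc descent is not effective for algebraic spaces in general.*
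2. *Fpqc descent is not effective for smooth algebraic stacks with smooth proper diagonal.*
3. *Let $G$ be a smooth connected commutative group over any algebraically closed field, and let $n\ge1$. The Artin $n$-stack $K(G,n)$ is an fpqc sheaf if and only if $n=1$, or $n=2$ and $G$ is affine, or $G$ is unipotent.*

**Method.** An induction on ideals of the base reduces Theorem A to the case where $F$ is known to be algebraic both modulo a function $f$ and after inverting $f$. A smooth chart modulo $f$ then lifts formally. Tannaka duality and Mathew's descent theorem make the formal lift effective. The main difficulty is to pass from this formal chart to a smooth one, since $F$ has no known noetherian model to which Artin approximation could apply. We construct an affine model of finite type over $F$ and smooth it by an explicit dilatation. The counterexamples come from almost ring theory.

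**Conventions.** Algebraic spaces and stacks are as in [SP], with no separation hypotheses. Fpqc sites are taken inside a fixed universe. We write $F/f$ for the closed substack $f=0$, and $F[1/f]$ for its open complement. Hats denote $f$-adic completion, and $\operatorname{Tot}$ denotes the homotopy limit of a cosimplicial object.

## 2. Results used

We use fpqc descent of quasi-affine morphisms, the fact that algebraic stacks with quasi-affine diagonal are fpqc stacks, and the deformation theory of representable morphisms [Ol]. We also use the following.

**(R1)** An fppf stack with a representable, flat, locally finitely presented cover by a scheme is algebraic ([Ar], [SP, 06DC]).

**(R2)** A quasi-compact quasi-separated algebraic stack is a cofiltered limit, with affine transition maps, of stacks of finite presentation over $\mathbb Z$. Every quasi-coherent sheaf on it is the union of its subsheaves of finite type [Ry3]. If a cofiltered limit of quasi-compact quasi-separated algebraic stacks with affine transition maps is affine, or has quasi-affine diagonal, then the same holds at all sufficiently late stages [Ry2, Theorem C].

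**(R3)** Let $X$ be an algebraic stack with quasi-affine diagonal and $X_0\subset X$ a closed substack. Every smooth morphism from an affine scheme to $X_0$ is the restriction of a smooth morphism from an affine scheme to $X$ [AHHR, Theorem 1.2].

**(R4)** Let $X$ be an algebraic stack of finite presentation over $\mathbb Z$. Let $Z$ be a noetherian affine scheme, complete along a closed subscheme $T$ of finite type over $\mathbb Z$. Suppose $Z\to X$ is *formally versal at $T$*: for nilpotent thickenings $T\subset T'\subset T''$ over $X$, every $X$-morphism $T'\to Z$ extending $T\subset Z$ extends to $T''$. Then $T\to X$ factors through a smooth morphism from an affine scheme to $X$ [AHHR, Theorems 1.1 and 2.3].

The next statement combines the Tannaka duality of Bhatt and Halpern-Leistner with descent theorems for complexes.

**Proposition 2.1.** *Let $X$ be a quasi-compact algebraic stack with quasi-affine diagonal.*

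(a) *If $B$ is $I$-adically complete, then $X(B)\simeq\lim X(B/I^n)$.*

(b) *For surjections $B_1\to B_0\leftarrow B_2$, we have $X(B_1\times_{B_0}B_2)\simeq X(B_1)\times_{X(B_0)}X(B_2)$.*

(c) *If $f\in B$ is a nonzerodivisor, then $X(B)\simeq X(B[1/f])\times_{X(\widehat B[1/f])}X(\widehat B)$.*

(d) *If moreover $B^\bullet$ is the Čech nerve of a faithfully flat $B$-algebra, then $X(\widehat B[1/f])\simeq\operatorname{Tot}X(\widehat{B^\bullet}[1/f])$.*

*Proof.* The assertions pass to limits in $X$, so by (R2) we may assume $X$ noetherian. Part (a) is then [BHL, Corollary 1.5].

Let $\mathcal D(-)$ denote the $\infty$-category of connective almost perfect complexes. By [BHL, Theorem 1.4 and the variant stated after it], for every ring $B$ the groupoid $X(B)$ is the space of symmetric monoidal functors $\mathcal D(X)\to\mathcal D(B)$ preserving finite colimits. So it suffices to prove (b)–(d) with $\mathcal D$ in place of $X$. For (b) this is [Lu, 16.2.0.2 and 16.2.3.1]. For (d) it is Mathew's theorem [Ma, Theorem 7.8]. Here derived and ordinary completions agree, because $f$ is a nonzerodivisor.

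Part (c) holds for the full derived categories [Lu, 7.4.0.1]. It remains to check that a complex $M$ lies in $\mathcal D(B)$ if its base changes to $B[1/f]$ and $\widehat B$ lie in $\mathcal D$. Note first that a module $N$ with $N[1/f]=0$ and $N\otimes\widehat B=0$ is zero. For $i\le-2$, the module $H_i(M)$ is $f$-power torsion, and $f$ is injective on it because $M\otimes^L B/f$ is connective. So it vanishes. The observation then shows that $H_{-1}(M)=0$ and that $H_0(M)$ is finitely generated. Choose $B^r\to M$ surjective on $H_0$ and repeat the argument with its fibre. Continuing in this way shows that $M$ is almost perfect. ∎

## 3. First properties

In Sections 3, 5 and 6, fix a faithfully flat ring map $R\to S$ with Čech nerve $S^\bullet$. Call an fpqc stack $F$ over $R$ **$S$-algebraic** if $F_S$ is algebraic with quasi-affine diagonal. Call it quasi-compact if $F_S$ is.

By descent, such an $F$ has quasi-affine diagonal. Hence every morphism from an affine scheme to $F$ is quasi-affine. Open substacks of $F$, and stacks quasi-affine over $F$, are again $S$-algebraic.

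If $F$ is quasi-compact, an affine atlas of $F_S$ gives a faithfully flat quasi-affine morphism $\pi:\operatorname{Spec}\Lambda\to F$. We call $\pi$ a *flat cover*. Quasi-coherent sheaves on $F$, their direct images under quasi-affine maps, and relative differentials are defined by descent along $\pi$.

**Lemma 3.1.** *Let $F=\lim F_i$ be a cofiltered limit of quasi-compact $S$-algebraic stacks with affine transition maps.*

(a) *Every quasi-affine morphism $U\to F$ of finite presentation descends to some $F_i$. So do the properties of being smooth, surjective, or an open immersion.*

(b) *If $F$ is an affine scheme, so is $F_i$ for large $i$.*

(c) *If $F$ is algebraic, so is $F_i$ for large $i$.*

*Proof.* (a) Choose a flat cover of one $F_i$. Its Čech nerve consists of quasi-affine schemes. Apply the limit theorems for schemes [EGA, §8 and 17.7.8] to the descent datum defining $U$, and then use quasi-affine descent.

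(b) By (R2), $(F_i)_S$ is affine for large $i$. Affineness descends along $R\to S$.

(c) Descend an affine atlas $U\to F$ to smooth surjections $U_i\to F_i$. By (b), $U_i$ is affine for large $i$. ∎

**Lemma 3.2.** *Let $F$ be $S$-algebraic, and let $F'\subset F$ be defined by a nilpotent ideal $J$. Every smooth $U'\to F'$ with $U'$ affine lifts to a smooth $U\to F$ with $U$ affine. In particular, $F$ is algebraic if $F'$ is.*

*Proof.* We may assume $J^2=0$. Put $M=\operatorname{Hom}(\Omega_{U'/F'},J|_{U'})$. Each $F_{S^n}$ is algebraic. By deformation theory, the groupoid of liftings over $S^n$ is nonempty and connected, with automorphism group $M\otimes_RS^n$.

Choose a lifting over $S=S^0$ and an isomorphism between its two pullbacks to $S^1$. The failure of the cocycle condition is a $2$-cocycle in $M\otimes_RS^\bullet$. This complex is exact in positive degrees, so the isomorphism can be corrected to a descent datum. The affine scheme and its smooth map to $F$ then descend. ∎

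**Lemma 3.3.** *Let $F$ be quasi-compact and $S$-algebraic. Let $F_1,F_2$ be algebraic closed substacks whose ideals satisfy $I_1I_2=0$. Then $F$ is algebraic.*

*Proof.* Since $(I_1\cap I_2)^2=0$, Lemma 3.2 lets us assume $I_1\cap I_2=0$. Choose an affine atlas $U_1\to F_1$, with restriction $U_0$ to $F_1\cap F_2$. By (R3), extend $U_0$ to a smooth $U_2\to F_2$ with $U_2$ affine.

Let $U$ be the affine pushout $U_1\sqcup_{U_0}U_2$. Its formation commutes with flat base change. Applying Proposition 2.1(b) over each $S^n$ and totalizing gives a morphism $U\to F$.

Pull back to a flat cover $\operatorname{Spec}\Lambda\to F$, so that $\Lambda=\Lambda_1\times_{\Lambda_0}\Lambda_2$. Each affine open of the pullback of $U$ is obtained by patching a smooth $\Lambda_1$-algebra and a smooth $\Lambda_2$-algebra along their common reduction to $\Lambda_0$. It is therefore smooth over $\Lambda$ ([Fe], [SP, 08KQ]). So $U\to F$ is smooth, and its image contains $F_1$. The complement of $F_1$ is an open substack of $F_2$, hence algebraic. ∎

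**Lemma 3.4.** *Let $F$ be $S$-algebraic, $f\in R$, and $W\to F$ a flat morphism with $W$ affine. Suppose that $W/f$ and $W[1/f]$ map into algebraic open substacks $O'\subset F/f$ and $O''\subset F[1/f]$. Then $W$ maps into a quasi-compact open $O\subset F$ such that $O/f$ and $O[1/f]$ are algebraic.*

*Proof.* We may assume $O''$ quasi-compact. Let $Y$ be an atlas of $F_S$, and let $Z\subset Y$ be the set of points mapping to neither $O'$ nor $O''$. It is the union of a closed subset of $Y/f$ and a closed subset of $Y[1/f]$. Hence it is pro-constructible, and its closure commutes with flat pullback [EGA, 2.3.10].

Applied to the two projections $Y\times_FY\to Y$, this shows that $Y\setminus\overline Z$ descends to an open $O\subset F$. Applied to $Y\times_FW\to Y$, it shows that $W$ maps into $O$. We have $O[1/f]=O''$ and $O/f\subset O'$. Finally, remove a closed subset of $O/f$ so that $O/f$ becomes a quasi-compact neighbourhood of the image of $W/f$. Then $O$ is quasi-compact. ∎

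## 4. Factoring through one smooth affine chart

A point of an algebraic stack lifts to an atlas étale locally. We need a global lift for affine points.

**Proposition 4.1.** *Let $X$ be a quasi-compact algebraic stack with quasi-affine diagonal. Every morphism $T\to X$ from an affine scheme factors through a smooth morphism $V\to X$ with $V$ affine.*

*Proof.* By (R2) there is an affine morphism $X\to X_0$, where $X_0$ is of finite type over $\mathbb Z$ with quasi-affine diagonal. A solution for $X_0$ pulls back to one for $X$. So we may assume that $X$, and then also $T$, is of finite type over $\mathbb Z$.

Étale locally on $T$ there is a closed $X$-immersion $T\subset V$ with $V$ affine and smooth over $X$. Call this a *local model*. Call a thickening $T\subset T_n$ over $X$ a *hull of order $n$* if, étale locally on $T$, it is the $n$-th infinitesimal neighbourhood of $T$ in a local model. We construct compatible hulls of all orders.

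*Order one.* Choose a finite free module $E$ and a map $E\to L_{T/X}$ that is surjective onto $H_0=\Omega_{T/X}$. Let $C$ be its cone and $M=H_1(C)$. The composite $L_{T/X}\to C\to M[1]$ defines a square-zero extension $T_1$ of $T$ over $X$.

Near a given point of $T$, we can make the relative dimension of a local model $V$ equal to the rank of $E$. If it is too small, multiply $V$ by an affine space. If it is too large, some function vanishing on $T$ has nonzero differential at the point, and we cut $V$ by this function.

Over a local ring, two surjections from finite free modules of equal rank onto the same module differ by an isomorphism. So, locally, $E\to L_{T/X}$ is isomorphic to $\Omega_{V/X}|_T\to L_{T/X}$. The cone of the latter is $L_{T/V}$. Hence $T_1$ is locally the first neighbourhood of $T$ in $V$, and it is a hull.

*From $n\ge1$ to $n+1$.* The hulls of order $n+1$ extending $T_n$ form a locally nonempty stack on $T_{\rm et}$. Let $Z,Z'$ be two objects. By smoothness of local models, there are locally maps $Z\to Z'$ and $Z'\to Z$ extending the identity of $T_n$. They are closed immersions, since they are the identity on $T_1$. They are isomorphisms, since a surjective endomorphism of a noetherian ring is bijective. So this stack is a gerbe.

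Let $I$ be the ideal of $T$ in $Z$. The automorphism sheaf of $Z$ is $\mathcal Hom(\Omega_{T_1/X}|_T,I^{n+1})$, and isomorphisms between objects respect its module structure. Thus the band is a coherent sheaf on $T$. As $T$ is affine, the gerbe has a global object $T_{n+1}$.

*Conclusion.* The scheme $Z=\operatorname{Spec}\lim\mathcal O(T_n)$ is noetherian and complete along $T$, with infinitesimal neighbourhoods $T_n$. Proposition 2.1(a) gives a morphism $Z\to X$.

We check that it is formally versal at $T$. Given $T\subset T'\subset T''$, we may assume that the ideal $J$ of $T'$ in $T''$ is an $\mathcal O_T$-module. Extensions of $T'\to Z$ exist étale locally, by smoothness of local models. They form a torsor under $\mathcal Hom(\Omega_{T_1/X}|_T,J)$, which is trivial because $T$ is affine. Now apply (R4). ∎

## 5. Gluing along a function

This section proves the main step.

**Proposition 5.1.** *Let $F$ be quasi-compact and $S$-algebraic, and let $f\in R$. If $F/f$ and $F[1/f]$ are algebraic, then $F$ is algebraic.*

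We keep these hypotheses throughout the section and fix a flat cover $\pi:\operatorname{Spec}\Lambda\to F$. By Lemma 3.2, every $F/f^n$ is algebraic. "Torsion" means $f$-power torsion.

**Lemma 5.2.** *For every torsion-free $R$-algebra $B$,*
$$F(\widehat B)\simeq\lim F(B/f^n),\qquad F(B)\simeq F(B[1/f])\times_{F(\widehat B[1/f])}F(\widehat B).$$

*Proof.* Put $B^\bullet=B\otimes_RS^\bullet$. Apply Proposition 2.1(a) and (c) to $F_S$ and to each term of $B^\bullet$. Totalizing gives
$$F(B)\simeq \operatorname{Tot}F(B^\bullet[1/f])\times_{\operatorname{Tot}F(\widehat{B^\bullet}[1/f])}\lim_n\operatorname{Tot}F(B^\bullet/f^n).$$
We compute the outer terms by fpqc descent. We compute the middle term by Proposition 2.1(d), applied to the algebraic stack $F[1/f]$. The result is
$$F(B)\simeq F(B[1/f])\times_{F(\widehat B[1/f])}\lim F(B/f^n),$$
naturally in $B$. Applying this to $\widehat B$ gives the first assertion, and the second follows. ∎

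**Lemma 5.3.** *A quasi-coherent sheaf $\mathcal M$ on $F$ that is torsion or torsion-free is the union of its quasi-coherent subsheaves of finite type.*

*Proof.* A torsion sheaf is a union of sheaves on the algebraic stacks $F/f^n$, so (R2) applies.

Let $\mathcal M$ be torsion-free. Put $M=\pi^*\mathcal M$, and let $L_0\subset M$ be finitely generated. We must find a subsheaf of finite type whose pullback contains $L_0$. By (R2), some subsheaf $\mathcal E\subset\mathcal M|_{F[1/f]}$ of finite type has pullback containing $L_0[1/f]$. Replace $\mathcal M$ by the subsheaf of sections that restrict into $\mathcal E$. Then $M[1/f]$ is finitely generated. Enlarging $L_0$, we may assume that $M/L_0$ is torsion.

Let $\mathcal L'=\ker(\mathcal M\to\pi_*(M/L_0))$. Then $\pi^*\mathcal L'\subset L_0$ by adjunction, and $\mathcal M/\mathcal L'$ is torsion. By the torsion case, there is $\mathcal L\supset\mathcal L'$ with $\mathcal L/\mathcal L'$ of finite type and $\pi^*\mathcal L\supset L_0$. The module $\pi^*\mathcal L/L_0$ is a quotient of $\pi^*(\mathcal L/\mathcal L')$, so it is finitely generated. Hence $\mathcal L$ is of finite type. ∎

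The next lemma is a smoothing argument in the style of Néron and of Elkik [El], from whom the device of making conormal modules free is taken. The modification is defined globally over $F$. Equations over $\Lambda$ serve only to choose exponents and to verify smoothness.

**Lemma 5.4.** *Suppose $\mathcal O_F$ is torsion-free. Let $T=\operatorname{Spec}B\to F$ be of finite type, and let $B\to A$ be a ring map. Assume:*

- *$B$ is torsion-free, $T[1/f]\to F$ is smooth, and $\Omega_{T/F}[1/f]$ is free;*
- *$A$ is torsion-free and $f$-adically complete, and $B\to A/f$ is surjective;*
- *each $U_n=\operatorname{Spec}A/f^n$ is smooth over $F/f^n$, and $\Omega_{U_1/F}$ is free.*

*Then there is a scheme $V$, smooth over $F$, with $V/f\cong U_1$ over $F$.*

*Proof.* We may assume $A\neq0$. Put $\Omega=\Omega_{T/F}$ and $I_n=\ker(B\to A/f^n)$. Let $e$ be the rank of $\Omega_{U_1/F}$.

*Step 1: normal directions.* Choose compatible bases of the modules $\Omega_{U_n/F}$. They give a surjection $\Omega\otimes_BA\to A^e$. Hence $\Omega\otimes_BA=N\oplus A^e$, where the kernel $N$ is finitely generated. By the conormal sequence, $N/f^n$ is the image of $d:I_n\to\Omega\otimes_BA/f^n$.

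Replace $T$ by $T\times\mathbb A^e$, sending the new coordinates to $0\in A$. This replaces $N$ by $N\oplus A^e$, so $N[1/f]$ is now free, say of rank $r$. The relative dimension of $T[1/f]$ is $\delta=r+e$. Choose $\nu_1,\dots,\nu_r\in N$ and $c\ge0$ such that
$$f^cN\subset\textstyle\sum A\nu_i.\tag{1}$$

*Step 2: local equations.* Cover $T\times_F\operatorname{Spec}\Lambda$ by finitely many affine opens $\operatorname{Spec}D$, and write $D=\Lambda[x_1,\dots,x_m]/K$. Each $D$ is flat over $B$, hence torsion-free. The algebra $D[1/f]$ is smooth over $\Lambda$, with free differentials of rank $\delta$. So $K[1/f]$ is finitely generated.

After adding $\delta$ variables that map to zero, $(K/K^2)[1/f]$ is free. Choose $h_1,\dots,h_{m-\delta}\in K$ giving a basis. Enlarge $c$ so that on every chart
$$f^c\,dK\subset\textstyle\sum D\,dh_j\quad\text{in }D^m,\tag{2}$$
$$(f^c+\kappa)K\subset(h)\Lambda[x][1/f]\quad\text{for some }\kappa\in K.\tag{3}$$
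For (2), the $dh_j$ are a basis of a direct summand of $D[1/f]^m$ containing $dK$; clear denominators in a projection onto it. For (3), apply Nakayama's lemma to $K[1/f]/(h)$.

*Step 3: the construction.* Put $a=2c+1$ and $b=4c+2$. Choose $g_1,\dots,g_r\in I_b$ with $dg_i=\nu_i$ in $\Omega\otimes_BA/f^b$. Define
$$B'=\text{image of }B[I_a/f^a]\longrightarrow B[1/f]/(g_1,\dots,g_r),\qquad V'=\operatorname{Spec}B'.$$
This construction commutes with flat base change on $T$. Since $I_1=I_a+fB$, the map $V'/f\to T$ factors through $U_1$.

We claim that $V'/f\to U_1$ is an isomorphism, and that $V'_\Lambda=V'\times_F\operatorname{Spec}\Lambda$ is smooth over $\Lambda$ in a neighbourhood of $f=0$.

The claim implies the lemma. Indeed, $V'[1/f]$ is of finite presentation over $F$, so the claim shows that $V'\to F$ is locally of finite presentation. Its smooth locus then commutes with flat base change, and so defines an open $V\subset V'$ containing $V'/f$.

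*Step 4: a matrix identity.* Fix a chart $D$ and a point of it lying over $U_1$. The algebra $D/I_bD$ is smooth over $\Lambda/f^b$, of relative dimension $e$. Put $s=m-e$. There are therefore a localization $O$ of $\Lambda[x]$ at one element not vanishing at the point, and elements $y_1,\dots,y_s\in O$, with two properties:

- the preimage of $I_bD$ generates the ideal $(f^b,y)$ of $O$;
- the map $y:\operatorname{Spec}O\to\mathbb A^s_\Lambda$ is smooth.

The ring $O'=O[z_1,\dots,z_s]/(y-f^az)$ is smooth over $\Lambda[z]$. In particular it is torsion-free, so $O'=O[y/f^a]$. Lift the $g_i$ to $O$. The part of $V'_\Lambda$ over $\operatorname{Spec}O/KO$ is the closed subscheme of $\operatorname{Spec}O'$ with ideal
$$\mathfrak a=O'\cap(K,g)O[1/f].$$

The column vector $\varphi=(h,g)$ has $m-\delta+r=s$ entries, all in $(f^b,y)$. Write
$$\varphi=Hy+f^bw,$$
where $H$ is an $s\times s$ matrix and $w$ is a vector over $O$.

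Put $\overline O=O/(f^b,y)$. The $dy_j$ form a basis of $\ker(\overline O^m\to\Omega_{\overline O/\Lambda})$. The quotient of this kernel by the span of $dK$ is $N\otimes_A\overline O$. By (1) and (2), each $f^{2c}dy_j$ is therefore a linear combination of the entries of $d\varphi=H\,dy$. So there is a matrix $H'$ over $O$ with
$$H'H\equiv f^{2c}\cdot\mathrm{Id}\pmod{(f^b,y)}.$$
Since $(f^b,y)\subset f^aO'$, we have $H'H=f^{2c}(\mathrm{Id}+fQ)$ for a matrix $Q$ over $O'$. Consequently
$$H'\varphi=f^{4c+1}\psi,\qquad \psi=(\mathrm{Id}+fQ)z+fH'w\equiv z\pmod f.\tag{4}$$

*Step 5: proof of the claim.* Let $Z=\operatorname{Spec}O'/(\psi)$. Then $Z/f=\operatorname{Spec}O/(f,y)$, which is the corresponding open of the pullback of $U_1$. Since $O'$ is smooth over $\Lambda[z]$, the Jacobian criterion shows that $Z$ is smooth over $\Lambda$ on a neighbourhood $Z^\circ$ of $Z/f$.

We have $\kappa\in(f^b,y)$, so $\kappa/f^c\in fO'$. Shrink $Z^\circ$ around $Z/f$ so that $1+\kappa/f^c$ and $\det(\mathrm{Id}+fQ)$ are units on it.

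On $Z^\circ[1/f]$ the matrix $H'$ is invertible, so $\varphi=0$ by (4). Then $K$ vanishes there by (3). As $Z^\circ$ is torsion-free, $\mathfrak a$ vanishes on $Z^\circ$. Conversely, (4) gives $(\psi)\subset\mathfrak a$. So $V'_\Lambda$ and $Z$ agree near $f=0$, which proves the claim. ∎

### Proof of Proposition 5.1

*Step 1: removing torsion.* Let $J\subset\mathcal O_F$ be the torsion ideal, and suppose that the closed substack $V(J)$ is algebraic. By Lemma 5.3, $J$ is a union of ideals $J_i$ of finite type. By Lemma 3.1(c), some $V(J_i)$ is algebraic. We have $f^nJ_i=0$ for some $n$, so Lemma 3.3 applies to $V(J_i)$ and $F/f^n$. Thus we may assume that $\mathcal O_F$ is torsion-free.

*Step 2: a formal chart.* Let $U_1\to F/f$ be smooth, with $U_1$ affine and $\Omega_{U_1/F}$ free. Such charts cover $F/f$. Since $F[1/f]$ is algebraic, it suffices to extend $U_1$ to a scheme smooth over $F$.

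By Lemma 3.2, choose compatible smooth lifts $U_n=\operatorname{Spec}A_n\to F/f^n$. Put $A=\lim A_n$, so that $A/f^n=A_n$. By flatness, the kernel of $f$ on $A_n$ is $f^{n-1}A_n$. Hence $A$ is torsion-free. Lemma 5.2 gives a morphism $\operatorname{Spec}A\to F$.

*Step 3: enlarging its generic fibre.* By Proposition 4.1 there is a factorization
$$\operatorname{Spec}A[1/f]\to\operatorname{Spec}C_0\to F[1/f]$$
with the second map smooth. Choose a finite projective $C_0$-module whose direct sum with $\Omega_{C_0/F}$ is free. Replacing $C_0$ by the symmetric algebra of this module, and using the zero section, we may assume that $\Omega_{C_0/F}$ is free.

Let $C=C_0[x_\alpha:\alpha\in A]$. It surjects onto $A[1/f]$ by $x_\alpha\mapsto\alpha$. Let $P\subset C$ be the preimage of $A$. The kernel of $P\to A$ is an ideal of $C$, so $f$ acts invertibly on it. Hence
$$P[1/f]=C,\qquad\widehat P=A.$$
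By Lemma 5.2, the given maps from $\operatorname{Spec}C$ and $\operatorname{Spec}A$ glue to a morphism $p:\operatorname{Spec}P\to F$.

*Step 4: an affine model of finite type.* As $p$ is quasi-affine, $\operatorname{Spec}P$ is a quasi-compact open of $\operatorname{Spec}_Fp_*\mathcal O$. By Lemma 5.3, $p_*\mathcal O$ is the union of its subalgebras $\mathcal B_i$ of finite type. By Lemma 3.1(a) and (b), for large $i$ the map $p$ factors through an open
$$\operatorname{Spec}B_0\subset\operatorname{Spec}_F\mathcal B_i$$
that is an affine scheme.

Let $\mathcal C_0$ be the direct image of $\mathcal O_{\operatorname{Spec}C_0}$ on $F$. Then $(p_*\mathcal O)[1/f]=\mathcal C_0[x_\alpha:\alpha\in A]$. The subalgebra $\mathcal B_i$ is of finite type, so it involves only the variables indexed by some finite set $\Sigma\subset A$. Put $C_1=C_0[x_\alpha:\alpha\in\Sigma]$.

The map $\operatorname{Spec}C\to\operatorname{Spec}_F\mathcal B_i$ thus factors over $F$ through $\operatorname{Spec}C_1$. The resulting map lands in $\operatorname{Spec}B_0$, because $\operatorname{Spec}C\to\operatorname{Spec}C_1$ is surjective. We obtain ring maps $B_0\to C_1\to A[1/f]$, and the image of $B_0$ lies in $A$.

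Both $U_1$ and $\operatorname{Spec}C_1$ are of finite type over $F$, hence over $B_0$. Enlarge $\Sigma$ so that it generates $A/f$ over $B_0$. Choose finitely many generators of $C_1$ over $B_0[1/f]$, and multiply them by a power of $f$ so that they map into $A$. Let $B\subset C_1$ be the $B_0$-algebra generated by these elements and by the $x_\alpha$ with $\alpha\in\Sigma$.

Then $B$ is torsion-free, $\operatorname{Spec}B$ is of finite type over $F$, and $B[1/f]=C_1$. The map $B\to A$ is surjective modulo $f$ and induces the given morphism $\operatorname{Spec}A\to F$. Lemma 5.4 now provides the required smooth extension of $U_1$. ∎

## 6. Proofs of the descent theorems

### Proof of Theorem A

Algebraicity is Zariski local on the base. So it suffices to show that every $S$-algebraic stack $F$ over $R$ is algebraic.

Fix a smooth morphism $W\to F_S$ with $W$ affine. Call an $R$-algebra $R'$ *good* if $W\times_R R'\to F_{R'}$ factors through an algebraic open substack. It suffices to prove that $R$ is good, since these open substacks cover $F$ as $W$ varies. Every $S$-algebra is good.

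*If a filtered colimit $R'=\operatorname{colim}R_i$ is good, then some $R_i$ is good.* Choose a quasi-compact algebraic open $O\subset F_{R'}$ containing the image of $W_{R'}$. The open $O_S$ descends to a quasi-compact open of $F_{S\otimes R_i}$ for some $i$. Its two pullbacks to $F_{S^1\otimes R_i}$ are quasi-compact and agree in the limit, hence for large $i$. So $O=\lim O_i$ for quasi-compact opens $O_i\subset F_{R_i}$. For large $i$, the open $O_i$ contains the image of $W_{R_i}$, and it is algebraic by Lemma 3.1(c).

*Every field $k$ over $R$ is good.* The nonzero ring $S\otimes_Rk$ is good, hence so is some finitely generated $k$-subalgebra $k'$. The map $F_{k'}\to F_k$ is faithfully flat and of finite presentation. The image of an algebraic open of $F_{k'}$ is therefore open, and it is algebraic by (R1).

Now suppose that $R$ is not good. By the first assertion and Zorn's lemma, $R$ has a quotient $R'$ that is not good but whose proper quotients are all good. We have $R'\ne0$.

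There is a nonzero $f\in R'$ such that $R'[1/f]$ is good. If $R'$ is not reduced, take $f$ nilpotent. If $R'$ is reduced, its localization at a minimal prime is a field, and the two assertions above provide $f$.

The ring $R'/f$ is also good. By Lemma 3.4 and Proposition 5.1, applied to $F_{R'}$, the ring $R'$ is good. This contradiction proves that $F$ is algebraic.

A descent datum of algebraic stacks with quasi-affine diagonal is a descent datum of fpqc stacks. It glues to an fpqc stack, which is algebraic by what we have just proved. Finally, a quasi-separated algebraic space has quasi-affine diagonal, and being a sheaf of sets is fpqc local. ∎

### Proof of Theorem B

The Isom spaces of an algebraic stack with quasi-separated diagonal have quasi-affine diagonal. So the first assertion follows from the second.

Let $X$ be as in the second assertion, and let $R\to S$ be faithfully flat. On $R$-algebras define the étale sheaf
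$$X^+(B)=\operatorname{Tot}X(B\otimes_RS^\bullet).$$
The map $X_R\to X^+$ is an equivalence on $S$-algebras. It is a monomorphism, because the Isom stacks of $X$ are fpqc stacks. It remains to lift a given $\xi\in X^+(R)$ to $X$, and we may do so étale locally on $R$.

Choose a smooth $U\to X$ with $U$ affine whose pullback along $\xi_S$ surjects onto $\operatorname{Spec}S$. Put $F=U_R\times_{X^+}\operatorname{Spec}R$. Each $F_{S^n}$ is algebraic with quasi-affine diagonal, and $F(B)=\operatorname{Tot}F(B\otimes_RS^\bullet)$. Hence $F$ is an fpqc stack, and Theorem A shows that it is algebraic. It is smooth and surjective over $R$, since it is so over $S$. It therefore has sections étale locally, and these lift $\xi$.

For a derived Artin stack $X$, use Postnikov towers, which are compatible with flat base change. Since $X$ is nilcomplete and infinitesimally cartesian, flat descent reduces to two cases: discrete rings $B$, and trivial extensions $B\oplus M[j]$ with covers pulled back from $B$. The first case has been proved. In the second, the fibre of $X(B\oplus M[j])\to X(B)$ over $x$ is $\operatorname{Map}(x^*L_X,M[j])$, which satisfies flat descent. ∎

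### Proof of Corollary C

An fpqc $G$-torsor is fpqc locally isomorphic to $G$. In case (2), an fpqc $G$-gerbe is fpqc locally isomorphic to $BG$, which is algebraic with quasi-affine diagonal. By Theorem A, the torsor or gerbe is algebraic.

It is flat, surjective and locally of finite presentation over the base, and it is smooth if $G$ is. So it has sections fppf locally, and étale locally in the smooth case. This proves (1). In case (2) it shows that $R^1\varepsilon_*G=R^2\varepsilon_*G=0$ for the change of topology $\varepsilon$, and the Leray spectral sequence gives the result. ∎

## 7. Counterexamples

Let $k$ be uncountable and algebraically closed. Fix a prime $\ell$ invertible in $k$, and put
$$V=k[t^{1/\ell^\infty}],\qquad\mathfrak m=(t^{1/\ell^j}:j\ge0).$$
The ideal $\mathfrak m$ is flat, $\mathfrak m\otimes_V\mathfrak m=\mathfrak m$, and $V/\mathfrak m=k$. If $t$ is injective on a module $M$, then $\mathfrak m\otimes_VM=\mathfrak mM$.

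### 7.1. Contracting a divisor preserves flat covers

For a $V$-algebra $B$ in which $t$ is a nonzerodivisor, put
$$B^\natural=B\times_{B/\mathfrak mB}k=k\oplus\mathfrak mB.$$
This is the functor $B\mapsto B_{!!}$ of Gabber and Ramero. The following lemma is theirs [GR, §§2.2 and 3.1]; we include a proof.

**Lemma 7.1.** *If $B\to B'$ is faithfully flat, so is $B^\natural\to B'^\natural$. The functor $\natural$ carries the Čech nerve of the first map to that of the second.*

*Proof.* The ideal $\mathfrak mB=\mathfrak m\otimes_VB^\natural$ is flat over $B^\natural$. The map $B^\natural\to B'^\natural$ is injective, with cokernel $\mathfrak mB\otimes_B(B'/B)$. The module $B'/B$ is flat over $B$, hence a filtered colimit of finite free modules. So the cokernel is flat over $B^\natural$, and this gives faithful flatness.

For faithfully flat $B$-algebras $B'$ and $B''$, consider the map of flat $B^\natural$-modules
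$$B'^\natural\otimes_{B^\natural}B''^\natural\to(B'\otimes_BB'')^\natural .$$
After tensoring with $B^\natural/\mathfrak mB$, both sides become $k$. After tensoring with $\mathfrak mB$, both become $\mathfrak m\otimes_V(B'\otimes_BB'')$. So the map is an isomorphism. ∎

**Proposition 7.2.** *Let $A$ be a $V$-algebra in which $t$ is a nonzerodivisor, and let $G$ be a smooth commutative $k$-group scheme. Suppose that $n=1$, or that $n=2$ and $G$ is affine. Then*
$$\operatorname{coker}\big(H^n_{\rm et}(A,G)\to H^n_{\rm et}(A/\mathfrak mA,G)\big)$$
*embeds in $H^{n+1}_{\rm fpqc}(A^\natural,G)$.*

*Proof.* Let $i$ be the closed immersion defined by $\mathfrak mA$. Since $G$ is smooth, there is an exact sequence
$$0\to\mathcal K\to G\to i_*G\to0$$
on $(\operatorname{Spec}A)_{\rm et}$. It suffices to embed $H^{n+1}_{\rm et}(A,\mathcal K)$.

Let $\tau$ be the topology on affine étale $A$-schemes whose coverings are single surjective morphisms. The presheaf $R\Gamma_{\rm et}(-,\mathcal K)$ satisfies $\tau$-descent, and its classes of positive degree vanish $\tau$-locally. Hence $H^*_\tau(A,\mathcal K)=H^*_{\rm et}(A,\mathcal K)$.

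For $\sigma\in\{\mathrm{et},\mathrm{fpqc}\}$ and $B$ étale over $A$, put
$$\Phi_\sigma(B)=\operatorname{fib}\big(R\Gamma_\sigma(B^\natural,G)\to R\Gamma_\sigma(k,G)\big).$$
This is a direct summand of $R\Gamma_\sigma(B^\natural,G)$. The square defining $B^\natural$ is a pushout of schemes [Fe], so $H^0\Phi_{\rm et}=\mathcal K$. The same square gives the second map in
$$\mathcal K\to\Phi_{\rm et}\to R\Gamma_{\rm et}(-,\mathcal K).$$
The composite is an isomorphism on $\tau$-hypercohomology. So $H^{n+1}_{\rm et}(A,\mathcal K)$ embeds in $\mathbb H^{n+1}_\tau(A,\Phi_{\rm et})$.

By Corollary C and the Leray spectral sequence, $\Phi_{\rm et}\to\Phi_{\rm fpqc}$ is an isomorphism on cohomology presheaves in degrees at most $n$, and is injective in degree $n+1$. Its cone thus lies in degrees at least $n+1$. Hence the map is injective on $\mathbb H^{n+1}_\tau$.

Finally, $\Phi_{\rm fpqc}$ is bounded below and satisfies $\tau$-descent, by Lemma 7.1. Therefore
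$$\mathbb H^{n+1}_\tau(A,\Phi_{\rm fpqc})=H^{n+1}\Phi_{\rm fpqc}(A)\subset H^{n+1}_{\rm fpqc}(A^\natural,G).\qquad∎$$

### 7.2. Classes that do not lift

We use classes of infinite order on singular schemes, of the kind found in [Gr] and [Ra]. Such classes cannot extend to a regular neighbourhood. Bhatt [Bh] used this idea to obstruct algebraization.

Fix $n\in\{1,2\}$. For $N$ a power of $\ell$, let
$$Y_N=\{y_0^N+\dots+y_{n+1}^N=1\}\subset\mathbb A^{n+2}_k,\qquad D_N=\{y_0\cdots y_{n+1}=0\}\subset Y_N.$$
The smooth varieties $Y_N$ form a tower under $y_i\mapsto y_i^\ell$. Make $\operatorname{colim}\mathcal O(Y_N)$ a $V$-algebra by setting $t^{1/N}=y_0\cdots y_{n+1}$ on $Y_N$. Let $A$ be its henselization along $\mathfrak m$.

Then $t$ is a nonzerodivisor in $A$, the ring $A$ is a filtered colimit of smooth $k$-algebras, and $A/\mathfrak mA=\operatorname{colim}\mathcal O(D_N)$. Define
$$R_n=A^\natural.$$
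Whether a pair is henselian depends only on its ideal, viewed as a non-unital ring [SP, 09XI]. So $R_n$ is a henselian local ring with residue field $k$.

**Lemma 7.3.** *Let $G$ be $\mathbb Z$ or a nonzero abelian variety if $n=1$, and let $G=\mathbb G_m$ if $n=2$. Regard $\Gamma=G(k)$ as a constant sheaf. Some class in the image of*
$$H^n_{\rm et}(A/\mathfrak mA,\Gamma)\to H^n_{\rm et}(A/\mathfrak mA,G)$$
*does not lift to $H^n_{\rm et}(A,G)$.*

*Proof.* On a smooth connected variety, $H^n_{\rm et}(-,G)$ injects into the Galois cohomology of the function field, so it is torsion. For $n=2$ this is [Gr]. For $n=1$ it holds because $G$ is the direct image of its restriction to the generic point, by normality for $\mathbb Z$ and by Weil's extension theorem for abelian varieties. Hence $H^n_{\rm et}(A,G)$ is torsion. It suffices to find a class of infinite order in the stated image.

Fix $N$. For nonempty $J\subset\{0,\dots,n+1\}$, let $Z_J\subset D_N$ be the locus where $y_j=0$ for all $j\in J$. It is smooth and connected if $|J|\le n$. It consists of $N$ points if $|J|=n+1$, and it is empty if $|J|=n+2$.

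Consider the Čech complex of étale sheaves for this closed cover:
$$C^p(G)=\bigoplus_{|J|=p+1}(Z_J\to D_N)_*G,\qquad 0\le p\le n.$$
There is a map $G\to C^\bullet(G)$, and $\Gamma\to C^\bullet(\Gamma)$ is a resolution. The hypercohomology spectral sequence of $C^\bullet(G)$ has
$$E_1^{p,s}=\bigoplus_{|J|=p+1}H^s_{\rm et}(Z_J,G),$$
with an edge map $\epsilon:E_1^{n,0}\to\mathbb H^n(D_N,C^\bullet(G))$.

For $q\in\Gamma$, let $c_q\in E_1^{n,0}$ equal $q$ at each point of $Z_{\{1,\dots,n+1\}}$ and zero elsewhere. It defines a class in $H^n_{\rm et}(D_N,\Gamma)$, whose image in $H^n_{\rm et}(D_N,G)$ we call $\alpha_q$. These classes are compatible as $N$ varies, and $\alpha_q$ maps to $\epsilon(c_q)$.

Define $\rho:E_1^{n,0}\to\Gamma$ by summing over all points, with sign $(-1)^i$ when $J$ omits $i$. Then $\rho(c_q)=Nq$. Each curve $Z_J$ contains two of the zero-dimensional strata, each with $N$ points, and they contribute with opposite signs. So $\rho$ kills the coboundaries of constant cochains in $E_1^{n-1,0}$.

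Modulo constants, $E_1^{n-1,0}$ is finitely generated. It is zero for $\mathbb Z$. It consists of homomorphisms from Jacobians for an abelian variety, and of units modulo constants for $\mathbb G_m$.

The only other differential entering position $(n,0)$ occurs for $n=2$, and its source is a subgroup of $E_1^{0,1}=\bigoplus_j\operatorname{Pic}(Z_{\{j\}})$. This group is finitely generated, because each $Z_{\{j\}}$ is open in a smooth surface in $\mathbb P^3$.

It follows that $\Gamma_N=\rho(\ker\epsilon)$ is finitely generated, and that it is zero for $G=\mathbb Z$. If $\alpha_q$ is torsion on $D_N$, then a nonzero multiple of $q$ lies in $\Gamma_N$.

For $G=\mathbb Z$, take $q=1$. In the other cases $\Gamma\otimes\mathbb Q$ is uncountable, so we can choose $q$ outside the $\mathbb Q$-span of all the $\Gamma_N$. Then $\alpha_q$ has infinite order on every $D_N$, hence on $\operatorname{Spec}A/\mathfrak mA$. ∎

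### Proof of Theorem D

Proposition 7.2 and Lemma 7.3 give the result for $\mathbb Z$, for $\mathbb G_m$, and for abelian varieties.

A non-affine smooth connected commutative group $G$ has a nonzero abelian quotient $E$, and $G(k)\to E(k)$ is surjective. Lift the point $q\in E(k)$ chosen above to $\tilde q\in G(k)$. The class $\alpha_{\tilde q}$ does not lift to $A$, because its image $\alpha_q$ does not. Apply Proposition 7.2. ∎

### Proof of Corollary E

(1) The quotient $G=\mathbb G_m/q^{\mathbb Z}$ is a smooth group algebraic space. It is an fpqc sheaf by Gabber's theorem, so $0\to\mathbb Z\to\mathbb G_m\to G\to0$ is exact in the fpqc topology. By Corollary C, $H^2_{\rm fpqc}(R_1,\mathbb G_m)=0$. Hence $H^1_{\rm fpqc}(R_1,G)$ surjects onto $H^2_{\rm fpqc}(R_1,\mathbb Z)\ne0$.

A $G$-torsor that is an algebraic space is smooth and surjective over the strictly henselian ring $R_1$, and so it is trivial. A nontrivial fpqc torsor is therefore not an algebraic space. Its cocycle on a trivializing cover is a non-effective descent datum for $BG$.

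(2) Let $E$ be an elliptic curve. A nontrivial fpqc $E$-gerbe over $R_1$ is fpqc locally $BE$. If it were algebraic, it would be smooth and surjective over $R_1$, hence trivial.

(3) The cases $n=1$, and $n=2$ with $G$ affine, follow from Theorem B. A unipotent $G$ is an iterated extension of copies of $\mathbb G_a$, so its étale and fpqc cohomology agree in all degrees.

Conversely, suppose that $K(G,n)$ is an fpqc sheaf. Then $H^i_{\rm et}(-,G)=H^i_{\rm fpqc}(-,G)$ for $i\le n$. We may enlarge the ground field so that it is uncountable. If $G$ is not affine, Theorem D forces $n=1$. If $G$ is affine and not unipotent, it has $\mathbb G_m$ as a direct factor, and Theorem D forces $n\le2$. ∎

## References

- [AHHR] J. Alper, J. Hall, D. Halpern-Leistner, D. Rydh, *Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts*, arXiv:2205.08623.
- [Ar] M. Artin, *Versal deformations and algebraic stacks*, Invent. Math. 27 (1974).
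- [Bh] B. Bhatt, *Algebraization and Tannaka duality*, Camb. J. Math. 4 (2016).
- [BHL] B. Bhatt, D. Halpern-Leistner, *Tannaka duality revisited*, Adv. Math. 316 (2017); arXiv:1507.01925.
- [BM] B. Bhatt, A. Mathew, *The arc-topology*, Duke Math. J. 170 (2021).
- [CSST] D. Carchedi, S. Scherotzke, N. Sibilla, M. Talpo, *On the profinite homotopy type of log schemes*, arXiv:1905.06243.
- [EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique IV*.
- [El] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. ENS 6 (1973).
- [Fe] D. Ferrand, *Conducteur, descente et pincement*, Bull. Soc. Math. France 131 (2003).
- [GR] O. Gabber, L. Ramero, *Almost ring theory*, Lecture Notes in Math. 1800.
- [Gr] A. Grothendieck, *Le groupe de Brauer II*, in *Dix exposés sur la cohomologie des schémas*.
- [LMB] G. Laumon, L. Moret-Bailly, *Champs algébriques*, Springer, 2000.
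- [Lu] J. Lurie, *Spectral Algebraic Geometry*.
- [Ma] A. Mathew, *Faithfully flat descent of almost perfect complexes in rigid geometry*, J. Pure Appl. Algebra 226 (2022); arXiv:1912.10968.
- [Ol] M. Olsson, *Deformation theory of representable morphisms of algebraic stacks*, Math. Z. 253 (2006).
- [Ra] M. Raynaud, *Faisceaux amples sur les schémas en groupes et les espaces homogènes*, Lecture Notes in Math. 119.
- [Ry1] D. Rydh, *Submersions and effective descent of étale morphisms*, arXiv:0710.2488.
- [Ry2] D. Rydh, *Noetherian approximation of algebraic spaces and stacks*, arXiv:0904.0227.
- [Ry3] D. Rydh, *Absolute noetherian approximation of algebraic stacks*, arXiv:2311.09208.
- [SP] *The Stacks Project*, cited by tag.
- [St] G. Stefanich, *Classification of fully dualizable linear categories*, arXiv:2307.16337.
- [To] B. Toën, *Descente fidèlement plate pour les n-champs d'Artin*, arXiv:0911.3554.
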